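\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bad}{\operatorname{Bad}}

\title{Circle averages and disjointness on every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every translation surface and every finite measure $\nu$ on the line, the spectral type of the flow in almost every direction is singular to $\nu$. It follows that on every surface the flows in almost every $k$-tuple of directions have a uniquely ergodic product, and that the circles about any point equidistribute along a set of radii of density one. This answers questions of Chaika--Hubert and Chaika--Forni. For almost every surface on each Teichm\"uller disc we also prove that circles equidistribute with no exceptional radii, for all centres outside a set of Hausdorff dimension at most one.
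\end{abstract}

\maketitle

Flash a lamp at a point $p$ of a translation surface $X$. At time $t$ the light occupies a circle of radius $t$, which the cone points have cut into many short arcs. Boshernitzan and Monteil asked how these arcs are distributed when $t$ is large (see \cite{CH}, \cite{Mon}). Kang and Knill \cite{KK} ask related questions about the density of wave fronts in billiards.

Let $\mu$ be the area on $X$, of total mass one, and let $F_\theta^t$ be the unit speed flow in direction $\theta$. We write $d\theta$ for normalized Lebesgue measure on the circle. The circle averages of a function $f$ are\footnote{If $p$ is a cone point, choose one outgoing ray in each direction, measurably in $\theta$. The results hold for every such choice, and hence also for the average over all rays.}
$$S_tf(p)=\int f(F_\theta^tp)\,d\theta .$$

\begin{defin}
The circles about $p$ \emph{equidistribute} if $S_tf(p)\to\int f\,d\mu$ as $t\to\infty$, for all $f\in C(X)$. Following \cite{CH}, we call $X$ \emph{illuminated by circles} if this holds for every $p$. We call $X$ \emph{weakly illuminated by circles} if for every $p$ the convergence holds along a set of radii $G_p$ of density one.
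\end{defin}

Chaika and Hubert \cite{CH} proved that $AX$ is weakly illuminated by circles for every $X$ and almost every $A\in SL_2(\R)$. They asked whether this holds for all surfaces. It does, and with some uniformity.

\begin{thm}\label{thm:weak}
Every translation surface $X$ is weakly illuminated by circles. Moreover, for every $f\in C(X)$,
\begin{equation}\label{eq:uniform}
\lim_{T\to\infty}\ \sup_{p\in X}\ \sup_{a\ge0}\ \frac1T\int_a^{a+T}\Big|S_tf(p)-\int f\,d\mu\Big|^2dt=0 .
\end{equation}
\end{thm}

Applying \eqref{eq:uniform} to finitely many bump functions gives:

\begin{cor}
For every $X$ and $\epsilon>0$ there is $T$ with the following property. For every $p$ and every interval of radii of length $T$, the circle about $p$ is $\epsilon$-dense for all radii in that interval outside a set of measure $\epsilon T$.
\end{cor}

Theorem \ref{thm:weak} is a consequence of the case $k=2$ of

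\begin{thm}\label{thm:product}
For every translation surface, every $k\ge1$ and almost every $(\theta_1,\dots,\theta_k)$, the flow $F_{\theta_1}\times\dots\times F_{\theta_k}$ is uniquely ergodic.
\end{thm}

In \cite{CH} this is proved for almost every surface in each $SL_2(\R)$-orbit. For individual surfaces, disjointness in almost every pair of directions was known for torus covers and, by Chaika's appendix to \cite{BF}, for Veech surfaces. On an arbitrary surface, Chaika and Forni \cite{CF} proved that $F_\theta\times F_\phi$ is ergodic for almost every $(\theta,\phi)$, and Arana-Herrera, Chaika and Forni \cite{ACF} determined when almost every $F_\theta$ is weakly mixing. These last two results concern eigenvalues. Chaika and Forni \cite[Section 1.2]{CF} asked whether, on every surface, almost every such product is uniquely ergodic, and whether almost every pair of flows is spectrally singular. Both answers are yes, because of the next theorem. Let $\sigma_\theta$ denote the maximal spectral type of $F_\theta$ on functions of mean zero.

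\begin{thm}\label{thm:spectral}
Let $X$ be any translation surface and $\nu$ any finite measure on $\R$. Then $\sigma_\theta\perp\nu$ for almost every $\theta$. In particular $\sigma_\theta\perp\sigma_\phi$ for almost every $(\theta,\phi)$.
\end{thm}

\begin{cor}\label{cor:disjoint}
Every probability preserving flow on a standard probability space is disjoint from $F_\theta$ for almost every $\theta$. In particular, on every surface each isomorphism class of directional flows has measure zero.
\end{cor}

The second sentence answers the last question of \cite{CH}.

Our final result removes the exceptional radii for typical surfaces. We identify the points of $AX$ with those of $X$. The circles on $AX$ depend only on the class of $A$ in the hyperbolic plane $\mathbb H=SO(2)\backslash SL_2(\R)$.

\begin{thm}\label{thm:allradii}
Let $X$ be any translation surface.
\begin{enumerate}
\item[(a)] For every $p\in X$, the circles about $p$ on $AX$ equidistribute for all $A\in\mathbb H$ outside a set of Hausdorff dimension at most $1$.
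\item[(b)] For almost every $A\in\mathbb H$, the circles about $p$ on $AX$ equidistribute for all $p$ outside a set of Hausdorff dimension at most $1$.
\end{enumerate}
\end{thm}

This falls short of showing that typical surfaces are illuminated by circles, since we do not prove that the exceptional set in (b) is empty. Whether every surface is illuminated by circles also remains open.

\subsection{Organization of the paper}
Section \ref{sec:background} lists the results we use. Section \ref{sec:reduction} deduces Theorems \ref{thm:weak} and \ref{thm:product} from Theorem \ref{thm:spectral}.

The main work is to prove Theorem \ref{thm:spectral} when $\nu$ has no atoms; atoms are covered by \cite{CF}. If the theorem failed, then near some frequency the spectral measures in many directions would look like multiples of $\nu$. Magnifying them while renormalizing the surface produces a limit object whose spectral measure is the same in all directions. In Section \ref{sec:criterion} we use cylinders to show that such a measure is a point mass. In Section \ref{sec:spectral} we choose magnifications for which this is impossible. The use of twisted ergodic integrals to study spectral measures at small scales comes from Bufetov--Solomyak \cite{BS} and Forni \cite{Fo}. The way cylinders enter is related to Veech's criterion \cite{Ve} and to the partial rigidity argument of \cite{CH}.

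Section \ref{sec:radii} proves Theorem \ref{thm:allradii} and is independent of Sections \ref{sec:reduction}--\ref{sec:spectral}. There we view the circles on $AX$ as ellipses on $X$, and prove an estimate in the spirit of Bourgain's circular maximal theorem \cite{Bo}. The method of obtaining such estimates from decoupling for the cone is due to Wolff \cite{Wo}; see also \cite{PS}.

\section{Background}\label{sec:background}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that does not depend on the parameters being varied.

\subsection{Translation surfaces}
See \cite{MT} for a general reference. Our surfaces are compact and connected, have area one, and carry a finite nonempty set $\Sigma$ containing the cone points. An orbit segment is \emph{regular} if it avoids $\Sigma$. The length of the shortest saddle connection is $\sys(X)$. Let $\mathcal D$ be the space of smooth functions on $X$ that are locally constant near $\Sigma$. It is dense in $C(X)$.

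We call a directional flow, or a product of such flows, \emph{uniquely ergodic} if the averages of each continuous function over regular orbit segments converge to its integral, uniformly as the length tends to infinity. This implies uniqueness of the invariant probability measure. For a single flow without saddle connections it is well known to be equivalent to it. We use the following facts.

\begin{enumerate}
\item[(T1)] On every surface, $F_\theta$ is uniquely ergodic for almost every $\theta$ \cite{KMS}.
\item[(T2)] In a direction without saddle connections every infinite orbit is dense. The set $\{\sys\ge\epsilon\}$ is compact in each stratum \cite{MT}.
\item[(T3)] There are at most $CL^2$ saddle connections of length at most $L$, where $C$ is uniform on compact subsets of a stratum \cite{Ma}, \cite{EM}.
\item[(T4)] For each stratum there are $a,L>0$ such that every surface in it contains a cylinder of area at least $a$ and circumference at most $L$ \cite{Vo}.
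\end{enumerate}

For $R\ge1$, let $X_{\theta,R}$ be obtained from $X$ by rotating the direction $\theta$ to the vertical and then applying $\operatorname{diag}(R,R^{-1})$. Applying (T4) to $X_{\theta,R}$ with $R\to\infty$ shows that \emph{every direction is a limit of directions of cylinders of area at least $a$}.

On any surface, $\Phi_u^t$ denotes the flow with velocity $(u,1)$, and we call $u$ its \emph{slope}. On $X_{\theta,R}$ it is expressed through the flows of $X$ by
\begin{equation}\label{eq:flows}
\Phi_u^t=F_{\theta-\arctan(u/R^2)}^{\kappa Rt},\qquad \kappa=(1+u^2R^{-4})^{1/2}.
\end{equation}

\begin{lem}\label{lem:nondiv}
Let $R_n\to\infty$, and let $\Theta_n$ be sets of directions whose measures are bounded away from zero. There are $\theta_n\in\Theta_n$ such that a subsequence of $X_{\theta_n,R_n}$ converges in the stratum to a surface with no horizontal saddle connection.
\end{lem}

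\begin{proof}
If $\sys(X_{\theta,R})<\epsilon$, then $X$ has a saddle connection $v$ with $|v|\le\epsilon R$ and $|v|\,|\sin\angle(v,\theta)|\le\epsilon/R$. By (T3), the set of such $\theta$ has measure
$$\lesssim\sum_{|v|\le\epsilon R}\frac{\epsilon}{R|v|}\lesssim\epsilon^2 .$$
So for a small fixed $\epsilon$ we can choose $\theta_n\in\Theta_n$ such that
$$\sys(X_{\theta_n,2^{-j}R_n})\ge\epsilon2^{-j/2}\quad\text{for all integers $j$ with }1\le2^j\le R_n .$$
The case $j=0$ gives a convergent subsequence. A horizontal saddle connection of length $\ell$ on the limit would satisfy $2^{-j}\ell\ge\epsilon2^{-j/2}$ for every $j\ge0$, which is impossible.
\end{proof}

\subsection{Spectral theory}
The spectral measure $\sigma_{\theta,f}$ of $f\in L^2(X)$ is defined by $\langle f\circ F_\theta^t,f\rangle=\int e^{it\lambda}\,d\sigma_{\theta,f}(\lambda)$. It is weakly continuous in $\theta$. For $k\in C_c^\infty(\R)$ put $\hat k(\xi)=\int k(t)e^{it\xi}dt$. Then
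\begin{equation}\label{eq:spectral}
\Big\|\int k(t)\,f\circ F_\theta^t\,dt\Big\|_2^2=\int|\hat k|^2\,d\sigma_{\theta,f}.
\end{equation}
We may take $\sigma_\theta=\sum_j2^{-j}\sigma_{\theta,f_j}$, where the $f_j\in\mathcal D$ are dense in the unit sphere of the mean zero subspace of $L^2(X)$. We need the following result.

\begin{thm*}[Chaika--Forni {\cite[Theorem 1.3]{CF}}]
For every translation surface and every $\alpha\neq0$, the set of $\theta$ for which $\alpha$ is an eigenvalue of $F_\theta$ has measure zero.
\end{thm*}

Together with (T1), which handles $\alpha=0$, this gives Theorem \ref{thm:spectral} for purely atomic $\nu$.

\subsection{Joinings}
A joining of probability preserving flows is an invariant measure of the product flow with the given marginals. Two flows are \emph{disjoint} if the product measure is their only joining. Conditional expectation with respect to a joining intertwines the two unitary groups, and maps functions of mean zero to functions of mean zero. If the spectral types on these subspaces are mutually singular, the intertwining operator vanishes there, so the flows are disjoint. Thus Theorem \ref{thm:spectral} implies Corollary \ref{cor:disjoint}.

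\section{Theorem \ref{thm:spectral} implies Theorems \ref{thm:weak} and \ref{thm:product}}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Mutual singularity is a Borel condition on pairs of measures. By (T1), Theorem \ref{thm:spectral} and Fubini's theorem, for almost every $(\theta_1,\dots,\theta_k)$ each $F_{\theta_j}$ is uniquely ergodic and
$$\sigma_{\theta_j}\perp(\delta_0+\sigma_{\theta_1})*\dots*(\delta_0+\sigma_{\theta_{j-1}})\qquad(2\le j\le k).$$
The convolution is the maximal spectral type of $F_{\theta_1}\times\dots\times F_{\theta_{j-1}}$, so this flow is disjoint from $F_{\theta_j}$.

Consider a weak limit of uniform measures on regular orbit segments of the $k$-fold product, with lengths tending to infinity. All its marginals equal $\mu$. Hence each time-$t$ map of the product is continuous almost everywhere for the limit measure, and so preserves it. The limit is therefore a joining. By induction on $j$, its projection to the first $j$ factors is $\mu^{\otimes j}$. So every such limit is $\mu^{\otimes k}$, as required.
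\end{proof}

The next argument is the one in \cite{CH}, where it is credited to Gou\"ezel. We only keep track of uniformity.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
We may assume $\int f\,d\mu=0$. Put
$$D_T(\theta,\phi)=\sup_{z,z'}\Big|\frac1T\int_0^Tf(F_\theta^tz)\overline{f(F_\phi^tz')}\,dt\Big|,$$
the supremum being over regular segments. The function $D_T$ is lower semicontinuous and bounded by $\|f\|_\infty^2$. By Theorem \ref{thm:product} it tends to zero almost everywhere. For any $p$, all but countably many rays from $p$ never hit $\Sigma$. Expanding the square therefore gives
$$\frac1T\int_a^{a+T}|S_tf(p)|^2dt\le\iint D_T(\theta,\phi)\,d\theta\,d\phi ,$$
and \eqref{eq:uniform} follows by dominated convergence.

Now let $(f_j)$ be dense in the unit ball of $C(X)$. The nonnegative function $t\mapsto\sum_j2^{-j}|S_tf_j(p)-\int f_j\,d\mu|^2$ has Ces\`aro limit zero. So it tends to zero along a set $G_p$ of density one.
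\end{proof}

\section{A criterion for a limit spectral measure to be a point mass}\label{sec:criterion}

A positive measure $\tau$ on $\R$ is \emph{tempered} if some negative power of $1+\xi^2$ is $\tau$-integrable. In that case the functions $\hat k$, $k\in C_c^\infty(\R)$, are dense in $L^2(\tau)$. We write $x,y$ for the horizontal and vertical coordinates on a surface, and $k^{(m)}$ for the $m$-th derivative of $k$. This section proves the following criterion.

\begin{prop}\label{prop:criterion}
Let $X_n\to Z$ in a stratum, where $Z$ has no horizontal saddle connection, and let $\beta_n\in\R$. For $m=0,1$, let $f_{n,m}$ be bounded smooth functions on $X_n\setminus\Sigma$ with $\sup|\partial_xf_{n,m}|\to0$, and let $\tau_m$ be a tempered measure. Suppose that for $m=0,1$, all $k\in C_c^\infty(\R)$ and all $u\in\Q$,
\begin{equation}\label{eq:hyp}
\Big\|\int k^{(m)}(t)\,e^{-i\beta_nt}f_{n,m}\circ\Phi_u^t\,dt\Big\|_{L^2(X_n)}^2\longrightarrow\int|\hat k|^2\,d\tau_m .
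\end{equation}
Then $\tau_0+\tau_1$ is concentrated at a single point.
\end{prop}

\subsection{The limit objects}
Let $\tilde Z$ be the universal cover of $Z\setminus\Sigma$, with deck group $\Gamma$ and developing map $(x,y)\colon\tilde Z\to\R^2$. For $\gamma\in\Gamma$ let $y(\gamma)=y(\gamma z)-y(z)$, which does not depend on $z$. Fix a unitary character $\chi$ of $\Gamma$. Let $L^2_\chi$ be the Hilbert space of functions $E$ on $\tilde Z$ such that $E\circ\gamma=\chi(\gamma)E$ for all $\gamma$ and $|E|\in L^2(Z)$. The flows $\Phi_u$ act unitarily on it.

Let $\varphi$ be a distribution on $\tilde Z$ with
\begin{equation}\label{eq:wave}
\partial_x\varphi=0,\qquad\varphi\circ\gamma=\chi(\gamma)\varphi\quad(\gamma\in\Gamma).
\end{equation}
On each rectangle, $\varphi$ is a distribution in $y$ alone. It can therefore be restricted to any regular orbit segment of $\Phi_u$. For $k\in C_c^\infty(\R)$ define
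$$W_uk(z)=\int k(t)\,\varphi(\Phi_u^tz)\,dt .$$
The \emph{domain} of $W_uk$ is the set of $z$ whose orbit is regular for all times in the convex hull of $\{0\}\cup\supp k$. It is open and has full measure. On it, $W_uk$ is smooth and $\partial_xW_uk=0$. Since $\varphi$ depends locally only on $y$, for $z$ in the domain we also have
\begin{equation}\label{eq:locconst}
W_{u'}k(z)=W_uk(z)\quad\text{for all $u'$ close enough to $u$.}
\end{equation}

\begin{defin}
A \emph{$\chi$-wave} is a distribution satisfying \eqref{eq:wave} such that, for each $k$, the functions $W_uk$ are bounded uniformly for $u$ in compact sets.
\end{defin}

Put
$$\Xi(\chi)=\{\xi\in\R:\ \chi(\gamma)=e^{i\xi y(\gamma)}\text{ for all }\gamma\in\Gamma\}.$$

\begin{lem}\label{lem:rigid}
Let $\varphi$ be a $\chi$-wave and $\tau$ a tempered measure. Suppose that $\|W_uk\|^2=\int|\hat k|^2d\tau$ for all $k\in C_c^\infty(\R)$ and all $u\in\Q$. Then $\tau$ is concentrated on $\Xi(\chi)$.
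\end{lem}

\begin{proof}
By \eqref{eq:locconst} and bounded convergence, $u\mapsto W_uk$ is continuous in $L^2_\chi$. So the hypothesis holds for all real $u$, and $\hat k\mapsto W_uk$ extends to a linear isometry
$$I_u\colon L^2(\tau)\to L^2_\chi .$$
By density, $u\mapsto I_u\psi$ is continuous for each $\psi\in L^2(\tau)$. Translating $k$ shows that
\begin{equation}\label{eq:intertwine}
(I_u\psi)\circ\Phi_u^t=I_u(e^{it\xi}\psi).
\end{equation}

Let $C$ be a cylinder of slope $u$. Let $\ell>0$ be the period of $\Phi_u$ on $C$, and $\chi(C)$ the value of $\chi$ on the core curve. Consider the arithmetic progression
$$P_C=\{\xi:\ e^{i\ell\xi}=\chi(C)\}.$$
Every $E\in L^2_\chi$ satisfies $E\circ\Phi_u^\ell=\chi(C)E$ over $C$. By \eqref{eq:intertwine}, $I_u\big((e^{i\ell\xi}-\chi(C))\psi\big)$ vanishes over $C$ for every $\psi$. The products $(e^{i\ell\xi}-\chi(C))\psi$ are dense among the elements of $L^2(\tau)$ that vanish on $P_C$. Hence
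\begin{equation}\label{eq:cyl}
\psi=0\ \ \tau\text{-a.e. on }P_C\quad\Longrightarrow\quad I_u\psi=0\ \text{ a.e. over }C .
\end{equation}

\smallskip\noindent
\textit{Step 1: $\tau$ is purely atomic.}
Choose $u_*$ such that $\Phi_{u_*}$ is ergodic on $Z$. Choose cylinders $C_j$ of area at least $a$ with slopes $u_j\to u_*$. After passing to a subsequence, $1_{C_j}$ converges weak-$*$ in $L^\infty(Z)$. The function $1_{C_j}$ is $\Phi_{u_j}$-invariant, and $g\circ\Phi_{u_j}^t\to g\circ\Phi_{u_*}^t$ in $L^2(Z)$ for all $g$ and $t$. So the limit is $\Phi_{u_*}$-invariant, and is thus a constant $a'\ge a$.

Let $\psi\in L^2(\tau)$ vanish at all atoms of $\tau$. Each $P_{C_j}$ is countable, so \eqref{eq:cyl} applies. Since $|I_{u_j}\psi|^2\to|I_{u_*}\psi|^2$ in $L^1(Z)$, we get
$$0=\int_{C_j}|I_{u_j}\psi|^2\longrightarrow a'\|\psi\|^2 .$$
Hence $\psi=0$.

\smallskip\noindent
\textit{Step 2: $\tau$ is concentrated on $P_C$ for every nonhorizontal cylinder $C$.}
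Let $\xi$ be an atom. By \eqref{eq:intertwine}, $|I_u1_{\{\xi\}}|$ is $\Phi_u$-invariant. By (T1) it equals the constant $\tau(\{\xi\})^{1/2}$ for almost every $u$, and by continuity it does so for every $u$. Taking $u$ to be the slope of $C$, we see from \eqref{eq:cyl} that $\xi\in P_C$.

\smallskip\noindent
\textit{Step 3: every atom $\xi$ lies in $\Xi(\chi)$.}
Fix one nonhorizontal cylinder $C$, with period $\ell$. Take $\zeta\in C_c^\infty(\R)$ of integral one, and put
$$k(t)=e^{-i\xi t}\,(\ell^{-1}1_{[0,\ell]}*\zeta)(t).$$
Then $\hat k(\xi)=1$, and $\hat k$ vanishes on the rest of $P_C$. By Step 2, $\hat k=1_{\{\xi\}}$ in $L^2(\tau)$.

Choose a slope $u$ with no saddle connection, and put $E=e^{-i\xi y}W_uk$. This function is nonzero, and it is $\Phi_u$-invariant by \eqref{eq:intertwine}. On the domain of $W_uk$ it is smooth and $\partial_xE=0$, so it is locally constant there. Every point of $\tilde Z$ has an infinite regular orbit in at least one time direction. Hence it has a neighbourhood that some $\Phi_u^t$ carries into the domain. By invariance, $E$ is almost everywhere constant near every point of $\tilde Z$. As $\tilde Z$ is connected, $W_uk$ is a nonzero constant multiple of $e^{i\xi y}$. Since $W_uk\in L^2_\chi$, this says that $\xi\in\Xi(\chi)$.
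\end{proof}

\subsection{Passing to the limit}
Assume the hypotheses of Proposition \ref{prop:criterion}. For a fixed $m$, write $f_n=f_{n,m}$, and let $W_{n,u}k$ be the function inside the norm in \eqref{eq:hyp}. It is defined for all real $u$.

\begin{lem}\label{lem:sup}
For each $k\in C_c^\infty(\R)$ and $U>0$, the functions $W_{n,u}k$ are bounded uniformly for $|u|\le U$ and $n$ large.
\end{lem}

\begin{proof}
Let $s=\inf_n\sys(X_n)>0$ and $\delta=s/(100(1+U))$. Translating $k$ amounts to composing $W_{n,u}k$ with the flow and multiplying by a constant of modulus one. Using a partition of unity, we may thus assume $\supp k\subset(-\delta/2,\delta/2)$. By continuity it is enough to consider points $z$ for which the segment $\{\Phi_u^tz:|t|\le\delta\}$ is regular.

On at least one of its two sides, this segment can be pushed horizontally through a distance $s/4$ without meeting $\Sigma$. Otherwise the first points of $\Sigma$ met on the two sides would be joined by a saddle connection shorter than $s$. The parallelogram swept out contains a rectangle $Q$ of width $s/8$ and vertical range $|y|\le\delta$, where $y$ is measured from the height of $z$. This rectangle is embedded, because its diameter is less than $s$. Fix a vertical segment $x=x_1$ of $Q$, and put
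$$g(y)=\int k^{(m)}(t)\,e^{-i\beta_n(y+t)}f_n(x_1,y+t)\,dt,\qquad|y|\le\delta/2 .$$
Since $\sup|\partial_xf_n|\to0$, we have $|W_{n,u}k(z)|=|g(0)|+o(1)$. For the same reason, at points $(x,y)\in Q$ with $|y|\le\delta/2$,
$$|W_{n,0}k|=|g(y)|+o(1),\qquad|W_{n,0}k'|=|g'(y)|+o(1).$$
All errors are uniform in $z$ and $u$. The Sobolev inequality on $[-\delta/2,\delta/2]$ now gives
$$|W_{n,u}k(z)|^2\lesssim\|W_{n,0}k\|_2^2+\|W_{n,0}k'\|_2^2+o(1).$$
The right side is bounded by \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Triangulate $Z$ by saddle connections. For large $n$ there are homeomorphisms $h_n\colon Z\to X_n$ that respect $\Sigma$, are affine on the triangles, and have derivatives tending uniformly to the identity. Pulling back the structure of $X_n$ gives developing maps $(x_n,y_n)\colon\tilde Z\to\R^2$, which we normalize so that they converge locally uniformly to $(x,y)$. On each compact subset of $\tilde Z$, for $n$ large, there is a unique map $j_n$ close to the identity with $(x_n,y_n)\circ j_n=(x,y)$. Pass to a subsequence along which
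$$\chi(\gamma)=\lim_ne^{-i\beta_ny_n(\gamma)}$$
exists for all $\gamma\in\Gamma$. The character $\chi$ does not depend on $m$.

Fix $m$, regard $f_n\circ h_n$ as a function on $\tilde Z$, and put
$$\varphi_n=(-\partial_y)^m\Big[\big(e^{-i\beta_ny_n}\,f_n\circ h_n\big)\circ j_n\Big].$$
The horizontal derivative of the function in brackets tends to zero uniformly. So on a relatively compact rectangle, $\varphi_n(x,y)-\varphi_n(x_1,y)\to0$ as distributions, where $x=x_1$ is any fixed vertical segment of the rectangle. The pairing of $\varphi_n(x_1,\cdot)$ with a test function has the same modulus as a value of $W_{n,0}k$, where $k$ is a fixed translate of that test function. By Lemma \ref{lem:sup} these pairings are bounded. A weakly bounded sequence of distributions has a convergent subsequence. By a diagonal argument, a subsequence of $\varphi_n$ converges to a distribution $\varphi$ on $\tilde Z$ with $\partial_x\varphi=0$. The maps $j_n^{-1}\gamma j_n$ are local translations converging to $\gamma$, so $\varphi\circ\gamma=\chi(\gamma)\varphi$.

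Let $z$ lie in the domain of $W_uk$. Cover its orbit segment by finitely many rectangles, and split $k$ by a partition of unity. In each rectangle, replace the orbit on $X_n$ by a vertical segment with the same heights, at a cost of $o(1)$. The convergence just proved then gives
$$e^{-i\beta_ny_n(z)}\,W_{n,u}k(h_nz)\longrightarrow W_uk(z).$$
By Lemma \ref{lem:sup}, $\varphi$ is a $\chi$-wave. The Jacobians of $h_n$ tend to one, so bounded convergence and \eqref{eq:hyp} give $\|W_uk\|^2=\int|\hat k|^2d\tau_m$ for $u\in\Q$. By Lemma \ref{lem:rigid}, both $\tau_0$ and $\tau_1$ are concentrated on $\Xi(\chi)$.

Finally, suppose $\xi\neq\xi'$ both belong to $\Xi(\chi)$. Then $e^{i(\xi-\xi')y}$ descends to a nonconstant continuous function on $Z\setminus\Sigma$ that is invariant under the horizontal flow. This contradicts (T2). So $\Xi(\chi)$ has at most one point.
\end{proof}

\section{Proof of Theorem \ref{thm:spectral}}\label{sec:spectral}

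\subsection{Choosing the scales}
We need scales at which a measure without atoms is visibly not a point mass. The mass near the centre may be far larger than the mass around it. We therefore use two normalizations, and in the second we suppress the centre by a factor $\xi^2$. This is the reason for the derivative $k'$ in Proposition \ref{prop:criterion}. Put
$$w_0(\xi)=\frac1{1+\xi^2},\qquad w_1(\xi)=\frac{\xi^2}{(1+\xi^2)^2}.$$

\begin{lem}\label{lem:scales}
Let $\nu$ and $\eta$ be finite measures on $\R$, where $\nu$ has no atoms. Let $\lambda_0\in\R$ and $B_r=[\lambda_0-r,\lambda_0+r]$. Suppose that
$$\liminf_{r\to0}\frac{\nu(B_r)}r>0,\qquad\lim_{r\to0}\frac{\eta(B_r)}{\nu(B_r)}=0 .$$
Then there are $\lambda_n\in\R$, $R_n\to\infty$ and $M_{n,0},M_{n,1}>0$ with the following properties, where $D_n$ denotes push-forward by $\lambda\mapsto R_n(\lambda-\lambda_n)$.
\begin{enumerate}
\item[(i)] For $m=0,1$,
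$$\int w_m\,dD_n\nu\lesssim M_{n,m},\qquad\int w_m\,dD_n\eta+R_n^{-2}=o(M_{n,m}).$$
\item[(ii)] $D_n\nu([-\frac14,\frac14])\ge M_{n,0}/10$ and $D_n\nu(\{1\le|\xi|\le2\})=M_{n,1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $r^{-3/2}\nu(B_r)$ is continuous, tends to $0$ as $r\to\infty$, and tends to $\infty$ as $r\to0$. Let $\rho=\rho_n$ be a point where it attains its maximum on $[1/n,\infty)$, and let $M=\nu(B_\rho)$. Then $\rho\to0$, $\rho^2=o(M)$, and $\nu(B_{2^i\rho})\le2^{3i/2}M$ for all $i\ge0$. Put $P(\lambda)=w_0((\lambda-\lambda_0)/\rho)$. The ratio $\eta(B_r)/\nu(B_r)$ is bounded and tends to zero with $r$. Summing over the intervals $B_{2^i\rho}$ therefore gives
\begin{equation}\label{eq:P}
\int P\,d\nu\lesssim M,\qquad\int P\,d\eta+\rho^2\le\epsilon_nM,\qquad\text{where }\epsilon_n\to0 .
\end{equation}

Let $[\lambda_n-s,\lambda_n+s]$ be a shortest subinterval of $B_\rho$ of $\nu$-measure $M/10$. By minimality, every interval of length $2s$ meets $B_\rho$ in a set of measure at most $M/10$. So the part of $B_\rho$ outside $[\lambda_n-4s,\lambda_n+4s]$ has measure at least $M/2$. This part is covered by the sets
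$$A_j=\{\lambda:\ r_j\le|\lambda-\lambda_n|\le2r_j\},\qquad r_j=2^js,$$
where $j$ runs over the integers with $4s\le r_j\le2\rho$. Thus $\sum_j\nu(A_j)\ge M/2$.

We have $w_1(\xi)\le\min(\xi^2,\xi^{-2})$ and $|\lambda_n-\lambda_0|\le\rho$. Consequently
\begin{equation}\label{eq:weights}
\sum_jw_1\Big(\frac{\lambda-\lambda_n}{r_j}\Big)\lesssim P(\lambda),\qquad\max_jw_0\Big(\frac{\lambda-\lambda_n}{r_j}\Big)\lesssim P(\lambda).
\end{equation}
By \eqref{eq:P} and the first of these bounds,
$$\sum_j\Big[\int w_1\Big(\frac{\lambda-\lambda_n}{r_j}\Big)\,d(\nu+\epsilon_n^{-1}\eta)+\epsilon_n^{-1}r_j^2\Big]\lesssim M\lesssim\sum_j\nu(A_j).$$
So for some $j$ the term in brackets is $\lesssim\nu(A_j)$. For this $j$, set
$$R_n=1/r_j,\qquad M_{n,0}=M,\qquad M_{n,1}=\nu(A_j).$$
Property (i) holds for $m=1$ by the choice of $j$. It holds for $m=0$ by \eqref{eq:P} and the second bound in \eqref{eq:weights}. Property (ii) holds because $s\le r_j/4$.
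\end{proof}

\subsection{Completion of the proof}
By Section \ref{sec:background}, it is enough to show that $\sigma_{\theta,f}\perp\nu$ for almost every $\theta$, when $f\in\mathcal D$ and $\nu$ has no atoms. Suppose this is false.

\smallskip\noindent
\textit{Step 1: a common Lebesgue point.}
Let $c(\theta,\lambda)$ be the derivative of $\sigma_{\theta,f}$ with respect to $\nu$ at $\lambda$. It is jointly measurable, and by assumption it is positive on a set of positive $d\theta\times\nu$ measure. By the differentiation theorem, for each $\theta$ and $\nu$-almost every $\lambda$,
$$\frac{|\sigma_{\theta,f}-c(\theta,\lambda)\nu|([\lambda-r,\lambda+r])}{\nu([\lambda-r,\lambda+r])}\longrightarrow0\qquad(r\to0).$$
Also $\liminf_{r\to0}\nu([\lambda-r,\lambda+r])/r>0$ for $\nu$-almost every $\lambda$.

By Fubini's theorem there are a point $\lambda_0$ with this last property and a set $\Theta$ of directions, of positive measure, such that the following holds. For $\theta\in\Theta$, the number $c(\theta)=c(\theta,\lambda_0)$ is positive, and the measure
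$$\eta_\theta=|\sigma_{\theta,f}-c(\theta)\nu|$$
satisfies $\eta_\theta(B_r)/\nu(B_r)\to0$. Shrinking $\Theta$, we may assume that this ratio is bounded uniformly in $\theta\in\Theta$ and $r>0$. By Lusin's theorem we may also assume that $\Theta$ is compact and that $c$ is continuous on it. By dominated convergence, Lemma \ref{lem:scales} applies to $\nu$ and $\eta=\int_\Theta\eta_\theta\,d\theta$. Let $\lambda_n$, $R_n$ and $M_{n,m}$ be as in that lemma.

\smallskip\noindent
\textit{Step 2: the limit measures.}
By (i), along a subsequence the measures $M_{n,m}^{-1}\xi^{2m}D_n\nu$ converge vaguely to tempered measures $\tau_m$, for $m=0,1$. The function $\xi^{2m}|\hat k(\xi)|^2$ is the product of $w_m$ and a continuous function vanishing at infinity. So (i) also gives
\begin{equation}\label{eq:taulimit}
\frac1{M_{n,m}}\int\xi^{2m}|\hat k|^2\,dD_n\nu\longrightarrow\int|\hat k|^2\,d\tau_m\qquad(k\in C_c^\infty(\R)).
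\end{equation}
By (ii),
\begin{equation}\label{eq:twoplaces}
\tau_0([-\tfrac14,\tfrac14])>0,\qquad\tau_1(\{1\le|\xi|\le2\})>0 .
\end{equation}

\smallskip\noindent
\textit{Step 3: the limit surface.}
For $\theta\in\Theta$ put
$$\mathcal E_n(\theta)=\sum_{m=0,1}\frac1{M_{n,m}}\int w_m\,dD_n\eta_\theta .$$
By (i), $\int_\Theta\mathcal E_n\,d\theta\to0$. Write $T_{n,u}\theta=\theta-\arctan(u/R_n^2)$. Translation is continuous in $L^1$. So for fixed $u$ and $\delta>0$, the set of $\theta\in\Theta$ such that $T_{n,u}\theta\notin\Theta$ or $\mathcal E_n(T_{n,u}\theta)>\delta$ has measure tending to zero.

A diagonal argument now gives sets $\Theta_n\subset\Theta$, with measures tending to that of $\Theta$, such that for each $u\in\Q$ we have $T_{n,u}\Theta_n\subset\Theta$ for large $n$, and $\sup_{\Theta_n}\mathcal E_n\circ T_{n,u}\to0$. Apply Lemma \ref{lem:nondiv} and pass to a subsequence. We obtain $\theta_n\in\Theta_n$ converging to some $\theta_*\in\Theta$, such that $X_n=X_{\theta_n,R_n}$ converges to a surface with no horizontal saddle connection.

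\smallskip\noindent
\textit{Step 4: the contradiction.}
Put $\beta_n=R_n\lambda_n$, and regard
$$f_{n,m}=(c(\theta_*)M_{n,m})^{-1/2}f$$
as a function on $X_n$. Horizontal lengths on $X_n$ are stretched by $R_n$, so by (i)
$$\sup|\partial_xf_{n,m}|\lesssim R_n^{-1}M_{n,m}^{-1/2}\to0 .$$

Fix $u\in\Q$ and $k$, and let $\theta_n'=T_{n,u}\theta_n$. By \eqref{eq:flows}, for $t\in\supp k$ the functions $f\circ\Phi_u^t$ and $f\circ F_{\theta_n'}^{R_nt}$ differ by $O(R_n^{-3})$. Replacing the first flow by the second therefore changes the norm in \eqref{eq:hyp} by $o(1)$. By \eqref{eq:spectral}, the square of the new norm is
$$\frac1{c(\theta_*)M_{n,m}}\int\xi^{2m}|\hat k|^2\,dD_n\sigma_{\theta_n',f}
=\frac{c(\theta_n')}{c(\theta_*)M_{n,m}}\int\xi^{2m}|\hat k|^2\,dD_n\nu+O(\mathcal E_n(\theta_n')).$$
We have $c(\theta_n')\to c(\theta_*)$ and $\mathcal E_n(\theta_n')\to0$. By \eqref{eq:taulimit}, the expression tends to $\int|\hat k|^2d\tau_m$.

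All hypotheses of Proposition \ref{prop:criterion} hold, so $\tau_0+\tau_1$ is concentrated at one point. This contradicts \eqref{eq:twoplaces} and proves the first assertion of Theorem \ref{thm:spectral}. The second follows by taking $\nu=\sigma_\phi$ and using Fubini's theorem. \qed

\section{Proof of Theorem \ref{thm:allradii}}\label{sec:radii}

Let $e_\theta=(\cos\theta,\sin\theta)$. The map $\theta\mapsto\arg(Ae_\theta)$ has derivative $|Ae_\theta|^{-2}$. So the circle averages on $AX$, written in terms of the flows of $X$, are
\begin{equation}\label{eq:ellipse}
S_t^Af(p)=\int f\big(F_\theta^{t/|Ae_\theta|}p\big)\,|Ae_\theta|^{-2}\,d\theta .
\end{equation}
Both parts of the theorem follow from the next estimate.

\begin{prop}\label{prop:few}
Let $f\in\mathcal D$ have mean zero, let $K\subset\mathbb H$ be compact, and let $\delta,\epsilon>0$. There is a constant $C$ such that, for all $p\in X$ and $R\ge1$, the set
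$$\Bad(p,R)=\Big\{A\in K:\ \sup_{R\le t\le2R}|S_t^Af(p)|>\delta\Big\}$$
can be covered by $CR^{1+\epsilon}$ balls of radius $1/R$.
\end{prop}

\subsection{Averages over sine curves}
We use the decoupling theorem for the cone in $\R^3$.

\begin{thm*}[Bourgain--Demeter {\cite[Theorem 1.2]{BD}}]
Let the Fourier transform of $g$ be supported in the $N^{-1}$-neighbourhood of the cone $\{(|\omega|,\omega):\omega\in\R^2,\ 1\le|\omega|\le2\}$. Partition this neighbourhood into sectors of angle about $N^{-1/2}$, and let $g_I$ be the Fourier restrictions of $g$ to the sectors. Then for every $\epsilon>0$,
$$\|g\|_6^2\le C_\epsilon N^\epsilon\sum_I\|g_I\|_6^2 .$$
\end{thm*}

Put $b_\theta=(1,\cos2\theta,\sin2\theta)$.

\begin{lem}\label{lem:sine}
Let $N\ge1$, and let $h(\theta,y)$ be measurable. Suppose that each $h(\theta,\cdot)$ has norm at most one in $L^2(\R)$ and in $L^\infty(\R)$, and has Fourier transform supported in $[N,2N]$. For $q\in\R^3$ put
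$$g(q)=\int h(\theta,q\cdot b_\theta)\,d\theta .$$
Then for every bounded $\Omega\subset\R^3$ and all $\delta,\epsilon>0$, the set $\{q\in\Omega:|g(q)|>\delta\}$ can be covered by $C(\Omega,\delta,\epsilon)N^{1+\epsilon}$ balls of radius $1/N$. The same holds with $[-2N,-N]$ in place of $[N,2N]$.
\end{lem}

\begin{proof}
The last sentence follows by complex conjugation. We may treat the two halves of the circle separately, so let $\theta$ range over $[0,\pi)$. Divide this range into intervals $I$ of length about $N^{-1/2}$, and let $g_I$ be the contribution of $I$ to $g$. Then $\|g_I\|_\infty\lesssim N^{-1/2}$.

Write $q=(q_0,q')$ with $q'\in\R^2$, and $h(\theta,y)=\int_N^{2N}\tilde h(\theta,\xi)e^{i\xi y}d\xi$. In the variable $\omega=\xi(\cos2\theta,\sin2\theta)$, the function $g_I(q_0,\cdot)$ has Fourier transform equal to a constant times $e^{iq_0\xi}\tilde h(\theta,\xi)1_I(\theta)/\xi$. By Plancherel's theorem, for every $q_0$,
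$$\int_{\R^2}|g_I(q_0,q')|^2dq'\lesssim\int_I\int_N^{2N}|\tilde h(\theta,\xi)|^2\,\frac{d\xi}{\xi}\,d\theta\lesssim N^{-3/2}.$$

Choose a Schwartz function $w(q_0)$ with Fourier transform supported in $[-1,1]$, such that $|w|\ge1$ on the $1$-neighbourhood $\Omega'$ of $\Omega$. The two bounds above give
$$\|wg_I\|_6^6\lesssim N^{-2}N^{-3/2}=N^{-7/2}.$$
The Fourier transform of $wg$ is supported within distance one of the cone $\{(|\omega|,\omega):N\le|\omega|\le2N\}$, and the $wg_I$ are its Fourier restrictions to sectors. After rescaling by $N$, the decoupling theorem gives
$$\int_{\Omega'}|g|^6\le\|wg\|_6^6\lesssim N^\epsilon\big(N^{1/2}N^{-7/6}\big)^3=N^{-2+\epsilon}.$$
By Bernstein's inequality, $|\nabla g|\lesssim N$. So if $|g(q)|>\delta$, then $|g|>\delta/2$ on a ball about $q$ of volume $\gtrsim N^{-3}$. Hence a $1/N$-separated set of such points in $\Omega$ has $\lesssim N^{1+\epsilon}$ elements.
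\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
We may assume that $R$ is large. All constants below are independent of $p$ and $R$. We make three approximations to \eqref{eq:ellipse}, each with error at most $\delta/4$.

First, divide $K$ into finitely many small pieces. On each piece we may replace the weight $|Ae_\theta|^{-2}$ by a bounded function $\psi(\theta)$ that does not depend on $A$.

Second, by (T1) and dominated convergence, there is $L$ such that
$$\int|\psi(\theta)|\,\sup_z\Big|\frac1L\int_0^Lf(F_\theta^sz)\,ds\Big|\,d\theta\le\frac\delta4 .$$
So we may replace $\psi(\theta)f(F_\theta^rp)$ by
$$H(\theta,r)=\psi(\theta)\Big(f(F_\theta^rp)-\frac1L\int_0^Lf(F_\theta^{r+s}p)\,ds\Big).$$
We discard the countably many rays that hit $\Sigma$. The functions $H$ and $\partial_rH$ are bounded. Moreover $H=\partial_rG$ for the bounded function
$$G(\theta,r)=-\frac{\psi(\theta)}L\int_0^L(L-s)f(F_\theta^{r+s}p)\,ds .$$

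For $A\in K$ and $R\le t\le2R$, define $q\in\R^3$ by
$$q\cdot b_\theta=(R/t)^2|Ae_\theta|^2\quad\text{for all }\theta .$$
Thus $q$ represents a positive definite quadratic form. It ranges over a compact set $\Omega$ of such forms, independent of $R$. The class of $A$ in $\mathbb H$ is recovered by normalizing the determinant, so it is a Lipschitz function of $q\in\Omega$. Choose $\zeta\in C_c^\infty(0,\infty)$ equal to one at all the values $q\cdot b_\theta$ with $q\in\Omega$. Put
$$h(\theta,y)=\zeta(y)H(\theta,Ry^{-1/2}).$$
Since $t/|Ae_\theta|=R(q\cdot b_\theta)^{-1/2}$, we have shown that
\begin{equation}\label{eq:approx}
\Big|S_t^Af(p)-\int h(\theta,q\cdot b_\theta)\,d\theta\Big|\le\frac\delta2 .
\end{equation}

Third, we localize $h$ in frequency. We have
$$|h|\lesssim1,\qquad|\partial_yh|\lesssim R,\qquad\Big|\int_{-\infty}^yh(\theta,y')\,dy'\Big|\lesssim\frac1R .$$
The last bound follows from $H=\partial_rG$ by integration by parts. Let $k$ be a Schwartz function with $\hat k$ compactly supported and equal to one near $0$, and let $k_N(y)=Nk(Ny)$. With convolution in $y$, the last two bounds give
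$$|h-h*k_N|\lesssim R/N,\qquad|h*k_N|\lesssim N/R .$$
So for a large constant $D$, the function $h$ differs from $h*(k_{DR}-k_{R/D})$ by at most $\delta/4$.

The Fourier transform of the latter function is supported where $|\xi|$ is comparable to $R$. By a fixed smooth partition of unity in $\xi/R$, it is a sum of a bounded number of functions $h_i$, each with Fourier support in $[N_i,2N_i]$ or $[-2N_i,-N_i]$, where $N_i$ is comparable to $R$. Each $h_i$ is the convolution of $h$ with a kernel of bounded $L^1$ norm. So each $h_i(\theta,\cdot)$ is bounded in $L^2$ and in $L^\infty$.

If $|S_t^Af(p)|>\delta$, then by \eqref{eq:approx} one of the integrals $\int h_i(\theta,q\cdot b_\theta)\,d\theta$ exceeds a fixed positive constant in modulus. By Lemma \ref{lem:sine}, such $q$ lie in $\lesssim R^{1+\epsilon}$ balls of radius $1/R$. Since $A$ is a Lipschitz function of $q$, the proposition follows.
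\end{proof}

\subsection{Completion of the proof}
A countable union of sets of dimension at most one has dimension at most one. So it is enough to fix $f$, $K$ and $\delta$ as in Proposition \ref{prop:few}, and to study the pairs $(A,p)\in K\times X$ with
\begin{equation}\label{eq:fail}
\limsup_{t\to\infty}|S_t^Af(p)|>2\delta .
\end{equation}
From now on $R$ runs over the powers of two.

\begin{proof}[Proof of (a)]
Fix $p$. If \eqref{eq:fail} holds, then $A\in\Bad(p,R)$ for infinitely many $R$. We have $\sum_RR^{1+\epsilon}R^{-(1+2\epsilon)}<\infty$. By Proposition \ref{prop:few}, the set of such $A$ has Hausdorff dimension at most $1+2\epsilon$, for every $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of (b)]
We may restrict $p$ to a compact set $X_0\subset X\setminus\Sigma$. Let $d=R^{-1-\epsilon}$, with $R$ large. The rays in \eqref{eq:ellipse} with $A\in K$ and $t\le2R$ have length at most $C_KR$.

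For $p\in X_0$, the flow $F_\theta$ carries the ball of radius $d$ about $p$ isometrically until the ball first meets $\Sigma$. If this happens before time $C_KR$, then there is a segment $v$ from $p$ to $\Sigma$ with $|v|\le C_KR+d$ and $|\sin\angle(v,\theta)|\le d/|v|$. Apply (T3) to $X$ with the extra marked point $p$. Uniformly in $p\in X_0$, the set of such $\theta$ has measure $\lesssim\sum_vd/|v|\lesssim dR$. Hence
\begin{equation}\label{eq:nearby}
|S_t^Af(p')-S_t^Af(p)|\lesssim R^{-\epsilon}
\end{equation}
whenever $p'$ is within distance $d$ of $p$, $A\in K$ and $t\le2R$.

Choose a $d$-dense subset of $X_0$ with $\lesssim R^{2+2\epsilon}$ points. Let $n_R(A)$ be the number of its points $p$ for which $A\in\Bad(p,R)$. By Proposition \ref{prop:few}, each $\Bad(p,R)$ has area $\lesssim R^{-1+\epsilon}$. So $\int_Kn_R(A)\,dA\lesssim R^{1+3\epsilon}$, and for almost every $A$,
$$\sum_Rn_R(A)\,R^{-(1+4\epsilon)}<\infty .$$
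By \eqref{eq:nearby}, a point of $X_0$ satisfying \eqref{eq:fail} lies, for infinitely many $R$, within distance $1/R$ of one of the $n_R(A)$ points counted. So for almost every $A$, the set of such points has Hausdorff dimension at most $1+4\epsilon$. Now let $\epsilon\to0$ along a sequence.
\end{proof}

\section{Open questions}

\begin{ques}
Can the exceptional set of centres in Theorem \ref{thm:allradii}(b) be taken to be empty? More generally, as asked in \cite{CH}, is every surface illuminated by circles?
\end{ques}

By Theorem \ref{thm:allradii}(b) and dominated convergence, $S_tf\to\int f\,d\mu$ in $L^2$ on almost every surface of each Teichm\"uller disc.

\begin{ques}
Does this mean convergence hold on every surface?
\end{ques}

\begin{ques}
Can the set of radii $G_p$ in Theorem \ref{thm:weak} be chosen independently of $p$?
\end{ques}

\begin{thebibliography}{KMS}

\bibitem[ACF]{ACF} F.~Arana-Herrera, J.~Chaika, G.~Forni, \textit{Weak mixing in rational billiards}, arXiv:2410.11117.

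\bibitem[Bo]{Bo} J.~Bourgain, \textit{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem[BD]{BD} J.~Bourgain, C.~Demeter, \textit{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) 182 (2015), 351--389.

\bibitem[BS]{BS} A.~Bufetov, B.~Solomyak, \textit{The H\"older property for the spectrum of translation flows in genus two}, Israel J. Math. 223 (2018), 205--259.

\bibitem[BF]{BF} C.~Burrin, S.~Fairchild, \textit{Pairs in discrete lattice orbits with applications to Veech surfaces}, with an appendix by J.~Chaika, arXiv:2211.14621.

\bibitem[CF]{CF} J.~Chaika, G.~Forni, \textit{Weakly mixing polygonal billiards}, arXiv:2003.00890.

\bibitem[CH]{CH} J.~Chaika, P.~Hubert, \textit{Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc}, Bull. London Math. Soc. 49 (2017), 755--769; arXiv:1510.05955.

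\bibitem[EM]{EM} A.~Eskin, H.~Masur, \textit{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem[Fo]{Fo} G.~Forni, \textit{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022), 4225--4276.

\bibitem[KK]{KK} E.~Kang, O.~Knill, \textit{Density of wave fronts}, arXiv:2501.14611.

\bibitem[KMS]{KMS} S.~Kerckhoff, H.~Masur, J.~Smillie, \textit{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. (2) 124 (1986), 293--311.

\bibitem[Ma]{Ma} H.~Masur, \textit{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990), 151--176.

\bibitem[MT]{MT} H.~Masur, S.~Tabachnikov, \textit{Rational billiards and flat structures}, Handbook of dynamical systems, Vol. 1A, North-Holland, Amsterdam, 2002, 1015--1089.

\bibitem[Mon]{Mon} T.~Monteil, \textit{Illumination dans les billards polygonaux et dynamique symbolique}, Thesis, 2005.

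\bibitem[PS]{PS} M.~Pramanik, A.~Seeger, \textit{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.

\bibitem[Ve]{Ve} W.~Veech, \textit{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984), 1331--1359.

\bibitem[Vo]{Vo} Y.~Vorobets, \textit{Periodic geodesics on generic translation surfaces}, Algebraic and topological dynamics, Contemp. Math. 385, Amer. Math. Soc., 2005, 205--258.

\bibitem[Wo]{Wo} T.~Wolff, \textit{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
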